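# Stable minimal hypersurfaces in positively curved five-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a five-manifold with nonnegative sectional curvature and uniformly positive scalar curvature. We prove that every complete two-sided stable minimal hypersurface in $X$ is totally geodesic, has vanishing normal Ricci curvature, and has at most quadratic volume growth. We assume no bounded geometry, properness or volume bound. This settles the critical dimension left open by Chodosh, Li and Stryker; the statement is false in every higher dimension. As a consequence, the Frankel and splitting theorems of Espinar and Rosenberg for properly embedded hypersurfaces hold up to dimension five, without bounded geometry.

## 1. Introduction

A two-sided minimal immersion $\Sigma^n\to X^{n+1}$, with unit normal $N$ and second fundamental form $A$, is *stable* if
$$
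\int_\Sigma\big(|A|^2+\mathrm{Ric}_X(N,N)\big)\varphi^2\le\int_\Sigma|\nabla\varphi|^2\qquad\text{for all }\varphi\in C_c^\infty(\Sigma).
$$
If $\Sigma$ is closed and $\mathrm{Ric}_X\ge0$, then taking $\varphi=1$ gives
$$
A\equiv0,\qquad \mathrm{Ric}_X(N,N)\equiv0. \tag{1.1}
$$
The basic question is which ambient curvature conditions force (1.1) when $\Sigma$ is only complete.

### Previous results

- In ambient dimension three, $\mathrm{Ric}_X\ge0$ suffices (Fischer-Colbrie–Schoen [FS], Schoen–Yau [SY2]).
- In dimension four, even $\sec_X>0$ does not suffice. Chodosh, Li and Stryker [CLS] proved (1.1) under $\sec_X\ge0$ (or $\mathrm{Ric}_2\ge0$, defined below), $\mathrm{Scal}_X\ge S_0>0$, and weakly bounded geometry. Hong and Wang [HW] recently removed bounded geometry when $\sec_X\ge0$.
- The theorem of [CLS] fails in dimensions six and higher. Its authors identified five as the critical dimension and left it open.
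- In dimension five, (1.1) was known for flat $\mathbb R^5$ [CLMS]. Uniformly positive bi-Ricci curvature forces $\Sigma$ to be compact (Shen–Ye [ShY]; see also [CMR]). Neither result covers even $\mathbb R^3\times S^2$ or $T^2\times S^3$.

Espinar and Rosenberg [ER] used [CLS] to prove Frankel and splitting theorems in dimension four. They singled out a higher-dimensional version of [CLS] as the essential missing ingredient for extending their results.

### New results

We write $\mathrm{Ric}_k\ge0$ if $\sum_{i=1}^k\sec(v,e_i)\ge0$ for all orthonormal $v,e_1,\dots,e_k$. This condition follows from $\sec\ge0$ and implies $\mathrm{Ric}\ge0$.

**Theorem A.** *Let $2\le n\le4$, and let $X^{n+1}$ be a Riemannian manifold with*
$$
\mathrm{Ric}_{n-1}\ge0,\qquad \mathrm{Scal}_X\ge S_0>0. \tag{1.2}
$$
*Then every complete, connected, two-sided stable minimal immersion $\Sigma^n\to X$ satisfies (1.1). Moreover, $\Sigma$ is parabolic, $\mathrm{Ric}_\Sigma\ge0$, and its intrinsic balls satisfy*
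$$
\operatorname{vol}B_r\le C S_0^{-1}r^{\,n-2},
$$
*where $C$ is an absolute constant.*

The main case is $n=4$. For $n=3$, the theorem removes bounded geometry from the $\mathrm{Ric}_2\ge0$ result of [CLS]. We use (1.2) only along the image of $\Sigma$, and $X$ need not be complete.

The range of dimensions is sharp. By [HW, Theorem 1.2], which builds on [CLS, Example 1.2], there is a complete $X_0^4$ with $\sec>0$ containing a complete two-sided stable minimal hypersurface $\Sigma_0$ that is not totally geodesic. Then $\Sigma_0\times S^k\subset X_0\times S^k$, for $k\ge2$, is a counterexample in each dimension at least six. The example $\Sigma_0\times S^1\subset X_0\times S^1$ shows that in dimension five the uniform scalar curvature bound cannot be weakened to $\mathrm{Scal}>0$.

Theorem A follows from an intrinsic statement.

**Theorem B.** *Let $(M^4,g)$ be complete and connected, and let $V\ge0$ be a smooth function with*
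$$
\int_M V\varphi^2\le\int_M|\nabla\varphi|^2\qquad\text{for all }\varphi\in C_c^\infty(M). \tag{1.3}
$$
*Suppose that $Q=\mathrm{Ric}+\frac34Vg$ is nonnegative and has at least two eigenvalues $\ge\kappa>0$ at every point. Then $M$ is parabolic, $V\equiv0$, and $\operatorname{vol}B_r\le C\kappa^{-1}r^2$, where $C$ is an absolute constant.*

Combining Theorem A with a splitting theorem of Cucinotta and Mondino [CM] gives the following.

**Corollary C.** *Let $X^{n+1}$, $2\le n\le4$, be complete and connected, and assume (1.2).*

1. *If $X$ has disconnected mean-convex boundary, then $X$ is isometric to a product $S\times[0,\ell]$.*
2. *If $\partial X=\emptyset$, then any two disjoint, connected, properly embedded, two-sided minimal hypersurfaces $\Sigma_1,\Sigma_2$ bound a region isometric to $\Sigma_1\times[0,\ell]$.*
3. *If $\partial X=\emptyset$ and a connected, properly embedded, two-sided minimal hypersurface $\Sigma$ does not separate $X$, then $X$ is the mapping torus of an isometry of $\Sigma$.*

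In dimension four and under bounded geometry assumptions, (2) and (3) are in [ER], and (1) is in [CM]. For dimension three, see [CM] and its references.

### The method

The proofs in [CLS] and [HW] rely on two-dimensional $\mu$-bubbles inside $\Sigma^3$. Our proof instead counts geodesics of a conformal metric $\tilde g=\rho^2g$, where $\Delta\rho+\frac34V\rho\le0$. The relevant measure is $\mu=\rho^2\operatorname{vol}_g$, because quadratic growth of $\mu$ on $\tilde g$-balls implies that $g$ is parabolic.

The usual Bishop–Gromov inequality is not available for $(\tilde g,\mu)$. We replace it with three steps.

1. A segment inequality holds for $(\tilde g,\mu)$. To prove it, we split each $\tilde g$-geodesic at the midpoint of its *$g$-length* (Section 3).
2. A long minimizing geodesic must usually be almost orthogonal to two eigendirections of $Q$. Invariance of Liouville measure then gives $\mu(\tilde B_R)\le CR^2$ at every scale where $\mu$ is doubling (Section 4).
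3. If $M$ is nonparabolic, an $L^6$ estimate for the logarithmic gradient of a Green potential produces a weight $\rho$ for which $\tilde g$ is complete and has arbitrarily large doubling scales (Sections 5 and 6). This contradicts nonparabolicity.

Several ingredients have precedents. Conformal changes by Jacobi functions appear in [SY2, F, ShY, CMR]. The segment inequality under Ricci bounds is due to Cheeger and Colding [CC], and Lemma 3.1(ii) is in the spirit of Wylie and Yeroshkin [WY]. Averaging the second variation over Liouville measure goes back to Green [Gre]. Codimension-two volume growth under positive scalar curvature is Gromov's idea [Gro]; see [Ge] for a recent proof when $\mathrm{Ric}\ge0$. Combining Bochner's formula with stability goes back to [SY1], and different gradient estimates for Green kernels under spectral Ricci bounds are proved in [CCMMR].

## 2. Theorem B implies Theorem A

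Put $q=\mathrm{Ric}_X(N,N)\ge0$ and $V=|A|^2+q$. Define a quadratic form $T$ on $T\Sigma$ by
$$
T(v,v)=\mathrm{Ric}_X(v,v)-\sec_X(v,N)\qquad(|v|=1).
$$
The condition $\mathrm{Ric}_{n-1}\ge0$ says exactly that
$$
\sec_X(v,w)\le\mathrm{Ric}_X(v,v)\qquad\text{for all orthonormal }v,w. \tag{2.1}
$$
In particular, $T\ge0$. Let $T_1\ge\dots\ge T_n$ be its eigenvalues, with orthonormal eigenvectors $e_i$. Using (2.1) twice,
$$
T_1=\sum_{i\ge2}\sec_X(e_1,e_i)\le\sum_{i\ge2}\mathrm{Ric}_X(e_i,e_i)\le\sum_{i\ge2}(T_i+q).
$$
Since $n\le4$, it follows that
$$
S_0\le\mathrm{Scal}_X=\operatorname{tr}T+2q\le6T_2+5q\le\tfrac{20}3\big(T_2+\tfrac34q\big).
$$

The Gauss equation gives $\mathrm{Ric}_\Sigma=T-A^2$. Since $A$ is trace free, $A^2\le\frac{n-1}{n}|A|^2g\le\frac34|A|^2g$. Hence
$$
\mathrm{Ric}_\Sigma+\tfrac34Vg\ \ge\ T+\tfrac34q\,g .
$$
The right side is nonnegative and has two eigenvalues $\ge\kappa:=3S_0/20$.

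Let $M=\Sigma\times\mathbb R^{4-n}$, and pull $V$ back to $M$. Inequality (1.3) follows from stability and Fubini's theorem, so Theorem B applies. It gives $V\equiv0$, which is (1.1), and therefore $\mathrm{Ric}_\Sigma=T\ge0$. It also gives $\operatorname{vol}B_r^\Sigma\le CS_0^{-1}r^{n-2}$. Since this growth is at most quadratic, $\Sigma$ is parabolic. ∎

## 3. Comparison geometry for a conformal weight

In Sections 3–6, $(M^4,g)$ is complete and connected. Gradients, norms, Laplacians and unmarked integrals refer to $g$.

Call a smooth function $\rho>0$ *admissible* if
$$
\Delta\rho\le0,\qquad Q_\rho:=\mathrm{Ric}-\frac{\Delta\rho}{\rho}\,g\ge0,\qquad \tilde g:=\rho^2g\ \text{ is complete}.
$$
Fix an admissible $\rho$ and a point $o\in M$. Write $d\mu=\rho^2\,d\mathrm{vol}_g$, let $\tilde d$ be the distance of $\tilde g$, and let $\tilde B_R$ be the $\tilde g$-ball of radius $R$ about $o$.

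For $x\in M$ and a $\tilde g$-unit vector $\omega\in T_xM$, let $t$ be $\tilde g$-arclength along the $\tilde g$-geodesic with initial vector $\omega$. Let $c(\omega)$ be its cut time. In polar coordinates about $x$, write
$$
d\mu=J(t,\omega)\,dt\,d\omega,\qquad 0<t<c(\omega).
$$
Let $s=\int_0^t\rho^{-1}dt$ be $g$-arclength along this geodesic, and let $e$ be its $g$-unit tangent.

**Lemma 3.1.** *Along each such geodesic, before the cut time, the following hold.*

(i) *$J/s^4$ is nonincreasing.*

(ii) $\displaystyle J(t,\omega)\le\rho(x)^2\Big(\int_0^t\rho^{-4/3}\,dt\Big)^3.$

(iii) *If $r<c(\omega)$ and $\psi$ is Lipschitz on $[0,r]$ with $\psi(0)=\psi(r)=0$, then*
$$
\int_0^r\rho^{-1}Q_\rho(e,e)\,\psi^2\,dt\le4\int_0^r\rho\,\Big(\frac{d\psi}{dt}\Big)^2dt .
$$

*Proof.* Regard $t=\tilde d(x,\cdot)$ as a function, so that $\nabla t=\rho e$. Primes denote $d/ds$. Put
$$
m=\frac{\Delta t}{\rho},\qquad y=(\log\rho)'.
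$$
The $\mu$-divergence of $\partial_t=\rho^{-2}\nabla t$ is $\rho^{-2}\Delta t$. Hence $(\log J)'=m$.

Differentiating $|\nabla t|=\rho$ gives $\nabla^2t(e,\cdot)=d\rho$. The trace of $\nabla^2t$ on $e^\perp$ is therefore $\rho(m-y)$, and
$$
|\nabla^2t|^2\ge|\nabla\rho|^2+\tfrac13\rho^2(m-y)^2 .
$$
Bochner's formula for $t$ reads
$$
\rho\Delta\rho+|\nabla\rho|^2=|\nabla^2t|^2+\rho^2(m'+my)+\rho^2\,\mathrm{Ric}(e,e).
$$
Combining the last two formulas,
$$
m'+\tfrac13\big(m^2+my+y^2\big)+Q_\rho(e,e)\le0. \tag{3.1}
$$
Since $m^2+my+y^2\ge\frac34m^2$, we also have
$$
m'+\tfrac14m^2+Q_\rho(e,e)\le0. \tag{3.2}
$$
Near $x$ we have $J=\rho(x)s^3(1+O(s))$, with a smooth remainder.

By (3.2), $J^{1/4}$ is concave in $s$. It vanishes at $s=0$, which proves (i).

By (3.1),
$$
\big(\rho^{1/3}(J^{1/3})'\big)'=\tfrac13(\rho J)^{1/3}\big(m'+\tfrac13m^2+\tfrac13my\big)\le0 .
$$
The initial value of $\rho^{1/3}(J^{1/3})'$ is $\rho(x)^{2/3}$. Thus $J^{1/3}\le\rho(x)^{2/3}\int\rho^{-1/3}ds$, which is (ii).

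Finally, multiply (3.2) by $\psi^2$ and integrate in $s$. The boundary terms vanish because $m=O(1/s)$ near $0$. We obtain
$$
\int Q_\rho(e,e)\psi^2\,ds\le\int\big(2m\psi\psi'-\tfrac14m^2\psi^2\big)ds\le4\int(\psi')^2ds,
$$
which is (iii). ∎

For almost every pair $(x,y)$ there is a unique minimizing $\tilde g$-geodesic from $x$ to $y$. Denote it by $\sigma_{xy}$.

**Lemma 3.2 (segment inequality).** *For every Borel function $\Phi\ge0$ and every $R>0$,*
$$
\iint_{\tilde B_R\times\tilde B_R}\Big(\int_{\sigma_{xy}}\Phi\,dt\Big)d\mu(x)\,d\mu(y)\le64R\,\mu(\tilde B_R)\int_{\tilde B_{2R}}\Phi\,d\mu .
$$

*Proof.* These geodesics have $\tilde g$-length less than $2R$ and lie in $\tilde B_{2R}$. We may therefore assume that $\Phi=0$ outside $\tilde B_{2R}$.

Split each $\sigma_{xy}$ into two arcs of equal $g$-length. By symmetry in $x$ and $y$, the two arcs contribute equally to the left side. Fix $x$, and consider the arc ending at $y$. Lemma 3.1(i) gives $J(t,\omega)\le16J(t_1,\omega)$ whenever $s(t)/2\le s(t_1)\le s(t)$. So the integral over $y$ is at most
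$$
\int d\omega\int_0^{\min(c(\omega),2R)}\Big(\int_0^t16\,\Phi(t_1,\omega)J(t_1,\omega)\,dt_1\Big)dt\le32R\int\Phi\,d\mu .
$$
Integrate over $x\in\tilde B_R$ and multiply by two. ∎

## 4. Quadratic volume at doubling scales

**Proposition 4.1.** *Let $\rho$ be admissible, and suppose that $Q_\rho$ has two eigenvalues $\ge\kappa>0$ at every point. If $\mu(\tilde B_{4R})\le D\mu(\tilde B_R)$, then*
$$
\mu(\tilde B_R)\le C(D)\,\kappa^{-1}R^2 .
$$

*Proof.* Write $B=\tilde B_R$.

**Step 1. On many geodesics, $\rho$ varies by a bounded factor.** Let $h=\log\rho$. Since $\Delta h\le-|\nabla h|^2$, integration by parts gives
$$
\int\varphi^2|\nabla h|^2\le4\int|\nabla\varphi|^2
$$
for compactly supported Lipschitz $\varphi$. Choose $\varphi=1$ on $\tilde B_{2R}$ and $\varphi=0$ outside $\tilde B_{4R}$, with $|\nabla\varphi|\le\rho/(2R)$. For $\Phi=|dh|_{\tilde g}=|\nabla h|/\rho$, this yields
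$$
\int_{\tilde B_{2R}}\Phi^2\,d\mu\le\frac{\mu(\tilde B_{4R})}{R^2},\qquad\text{and so}\qquad\int_{\tilde B_{2R}}\Phi\,d\mu\le\frac{D\mu(B)}R .
$$

Call $(x,y)\in B\times B$ *good* if $y\neq x$, $y$ is not a cut point of $x$, and $\int_{\sigma_{xy}}\Phi\,dt\le128D$. By Lemma 3.2 and Markov's inequality,
$$
(\mu\otimes\mu)(\text{good pairs})\ge\tfrac12\mu(B)^2. \tag{4.1}
$$
Put $\Lambda=e^{128D}$. Along the geodesic joining a good pair,
$$
\Lambda^{-1}\rho(x)\le\rho\le\Lambda\rho(x). \tag{4.2}
$$

**Step 2. From pairs to directions.** On the unit tangent bundle of $\tilde g$, the Liouville measure $d\mathcal L=\rho^4\,d\mathrm{vol}_g\,d\omega$ is invariant under the geodesic flow $\phi_t$. We also use the measure
$$
d\lambda=\rho^{-4}d\mathcal L=d\mathrm{vol}_g\,d\omega .
$$

For $0<r\le R$, let $P_r$ be the set of good pairs with $r<\tilde d(x,y)\le2r$. Let $\mathcal G_r$ be the set of $(x,\omega)$ such that $x\in B$, $c(\omega)>r$, and (4.2) holds along the geodesic for $0\le t\le r$.

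If $(x,y)\in P_r$, then the initial vector of $\sigma_{xy}$ lies in $\mathcal G_r$. At $y$, Lemma 3.1(ii) gives $J\le8\Lambda^4r^3\rho(x)^{-2}$. Since $d\mu(x)=\rho(x)^2d\mathrm{vol}_g(x)$, polar coordinates give
$$
(\mu\otimes\mu)(P_r)\le8\Lambda^4r^4\,\lambda(\mathcal G_r). \tag{4.3}
$$

**Step 3. There are few such directions.** For a $\tilde g$-unit vector $\omega$ at $z$, let $e=\rho(z)\omega$ be the corresponding $g$-unit vector. Define
$$
\mathcal Z_r=\big\{(z,\omega):z\in\tilde B_{2R},\ \ Q_\rho(e,e)\le256\Lambda^2\rho(z)^2r^{-2}\big\}.
$$
For $(x,\omega)\in\mathcal G_r$, apply Lemma 3.1(iii) with $\psi=\min(t,r-t)/r$. Since $\psi\ge\frac14$ on $[r/4,3r/4]$, (4.2) gives
$$
\int_{r/4}^{3r/4}\rho^{-2}Q_\rho(e,e)\,dt\le\frac{64\Lambda^2}{r}.
$$
Consequently $\phi_t(x,\omega)\in\mathcal Z_r$ for a set of times $t\in[0,r]$ of measure at least $r/4$. Using (4.2) again, and then the invariance of $\mathcal L$,
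$$
\frac r4\,\lambda(\mathcal G_r)\le\Lambda^4\int_0^r\!\!\int_{\mathcal G_r}\big(\rho^{-4}\mathbf 1_{\mathcal Z_r}\big)\circ\phi_t\;d\mathcal L\,dt\le\Lambda^4\,r\,\lambda(\mathcal Z_r). \tag{4.4}
$$

At each point there are orthonormal coordinates in which $Q_\rho(e,e)\ge\kappa(e_1^2+e_2^2)$. The set $\{e\in S^3:e_1^2+e_2^2\le\delta\}$ has measure $2\pi^2\min(\delta,1)$. Integrating over $z$,
$$
\lambda(\mathcal Z_r)\le\frac{512\pi^2\Lambda^2}{\kappa r^2}\,\mu(\tilde B_{2R}). \tag{4.5}
$$

Together, (4.3)–(4.5) give
$$
(\mu\otimes\mu)(P_r)\le C\Lambda^{10}D\,\kappa^{-1}r^2\mu(B).
$$
Sum over $r=2^{-k}R$, $k\ge0$, and compare with (4.1). The result is $\mu(B)^2\le C(D)\kappa^{-1}R^2\mu(B)$. ∎

## 5. Construction of the weight

An arbitrary positive supersolution can give an incomplete conformal metric. The next proposition constructs one that decays slowly enough.

**Proposition 5.1.** *Suppose that $M^4$ is nonparabolic, that the smooth function $V\ge0$ satisfies (1.3), and that $\mathrm{Ric}\ge-\frac34Vg$. Then there is an admissible $\rho$ such that $\Delta\rho+\frac34V\rho\le0$ and $\mu(\tilde B_R)$ grows at most polynomially in $R$.*

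### 5.1. Preliminaries

We recall some standard potential theory; see [Gri]. The manifold $M$ is *parabolic* if there are compactly supported Lipschitz functions $\varphi_j\to1$ locally uniformly with $\int|\nabla\varphi_j|^2\to0$. If $M$ is nonparabolic, then for each compact set $K$,
$$
\int_K\varphi^2\le C_K\int|\nabla\varphi|^2\qquad\text{for all }\varphi\in\mathrm{Lip}_c(M). \tag{5.1}
$$
In that case the completion $\mathcal D$ of $\mathrm{Lip}_c(M)$ in the norm $\|\nabla\varphi\|_2$ is a Hilbert space contained in $W^{1,2}_{\rm loc}$. Inequalities (1.3) and (5.1) extend to $\mathcal D$. We use three elementary facts:

- The $L^2_{\rm loc}$ limit of a bounded sequence in $\mathcal D$ belongs to $\mathcal D$.
- Since $M$ is complete, $W^{1,2}(M)\subset\mathcal D$.
- Every nonnegative element of $\mathcal D$ is a limit in $\mathcal D$ of nonnegative functions in $\mathrm{Lip}_c(M)$.

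By *standard cutoffs* we mean functions $0\le\varphi\le1$ in $\mathrm{Lip}_c(M)$ that equal $1$ on an exhausting family of balls and satisfy $\sup|\nabla\varphi|\to0$.

Fix a nonzero $\chi\in C_c^\infty(M)$ with $\chi\ge0$, and put $K=\operatorname{supp}\chi$. Let $\Omega_j\supset K$ be an exhaustion by smooth, bounded, connected domains. Solve $-\Delta G_j=\chi$ in $\Omega_j$ with zero boundary values. By (5.1),
$$
\|\nabla G_j\|_2^2=\int\chi G_j\le C\|\nabla G_j\|_2 .
$$
So $G_j$ increases to a smooth function $G>0$ with $-\Delta G=\chi$ and $\int|\nabla G|^2<\infty$.

For $0\le\tau\le1$, set
$$
f_\tau=-\log(G+\tau),\qquad w_\tau=|\nabla f_\tau|,\qquad w=w_0 .
$$
Then $\Delta f_\tau=w_\tau^2+\chi/(G+\tau)$. Multiplying by $\varphi^2$ and integrating by parts gives the Hardy inequality
$$
\int w_\tau^2\varphi^2\le4\int|\nabla\varphi|^2\qquad\text{for all }\varphi\in\mathcal D. \tag{5.2}
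$$

Let $Y=|\nabla G|^2$. Outside $K$, the function $G$ is harmonic, so the refined Kato inequality $|\nabla^2G|^2\ge\frac43\big|\nabla|\nabla G|\big|^2$ holds. Bochner's formula gives
$$
\Delta Y\ge\frac23\frac{|\nabla Y|^2}{Y}-\frac32VY\qquad\text{on }M\setminus K. \tag{5.3}
$$
Quotients of this kind are defined to be zero where the denominator vanishes. The inequality remains true at those points, since they are minima of $Y$.

For a constant $b>0$, put $Z=e^{bf_\tau}Y$. Outside $K$,
$$
\Delta Z=e^{bf_\tau}\big(\Delta Y+2b\,\nabla f_\tau\cdot\nabla Y+(b+b^2)w_\tau^2Y\big),\qquad e^{bf_\tau}\nabla Y=\nabla Z-bZ\nabla f_\tau .
$$
Substituting (5.3), we obtain on $M\setminus K$
$$
\Delta Z\ge\frac23\frac{|\nabla Z|^2}{Z}+\frac{2b}3\nabla f_\tau\cdot\nabla Z+\Big(b-\frac{b^2}3\Big)w_\tau^2Z-\frac32VZ. \tag{5.4}
$$

Both $Y$ and $Z$ are squared norms of smooth vector fields whose $C^2$ norms on $K$ are bounded independently of $\tau$. Hence **(5.3) and (5.4) hold on all of $M$ after subtracting $C\mathbf 1_K$ from their right sides**, with $C$ independent of $\tau$.

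### 5.2. An integral gradient estimate

**Lemma 5.2.** $\displaystyle\int_Mw^6\,G^{-1/10}<\infty.$

*Proof.* **Step 1. $Y$ belongs to $\mathcal D$.** Let $u=|\nabla G|$, $u_k=\min(u,k)$ and $\psi_k=uu_k$. Then $\psi_k\in L^2$, because $\psi_k\le ku$. Almost everywhere, (5.3) says
$$
\tfrac12\Delta Y\ge\tfrac43|\nabla u|^2-\tfrac34Vu^2-C\mathbf 1_K .
$$
Multiply by $\varphi^2u_k^2$, where $\varphi$ is a standard cutoff, and integrate by parts.

On $\{u<k\}$, the terms quadratic in $\nabla u$ add up to $\frac{10}3\varphi^2u^2|\nabla u|^2=\frac56\varphi^2|\nabla\psi_k|^2$. On $\{u\ge k\}$, they equal $\frac43\varphi^2|\nabla\psi_k|^2$. Also, $u_k|\nabla u|\le|\nabla\psi_k|$. Applying (1.3) to $\varphi\psi_k$, we get
$$
\frac56\int\varphi^2|\nabla\psi_k|^2\le\frac34\int|\nabla(\varphi\psi_k)|^2+2\int\varphi\psi_k|\nabla\varphi||\nabla\psi_k|+C .
$$
Since $\frac56>\frac34$, Young's inequality gives
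$$
\int\varphi^2|\nabla\psi_k|^2\le C\int\psi_k^2|\nabla\varphi|^2+C,
$$
with $C$ independent of $k$ and $\varphi$. Letting $\varphi\to1$ shows that $\psi_k\in W^{1,2}(M)$ and that the sequence $\psi_k$ is bounded in $\mathcal D$. Hence its limit $Y$ lies in $\mathcal D$.

**Step 2. A bound independent of $\tau$.** Take $b=41/20$ and $\tau>0$. The function $e^{bf_\tau}$ is bounded, and its gradient is bounded by $C_\tau w_\tau$. By (5.2), multiplication by it preserves $\mathcal D$. Thus $Z\in\mathcal D$.

Test the global form of (5.4) against nonnegative functions in $\mathrm{Lip}_c(M)$ that converge to $Z$ in $\mathcal D$ and almost everywhere. Fatou's lemma applies to the term $|\nabla Z|^2/Z$. All other terms converge, by (1.3), (5.1) and (5.2). The same approximation gives
$$
\int Z\,\nabla f_\tau\cdot\nabla Z=-\frac12\int Z^2\Delta f_\tau\ge-\frac12\int w_\tau^2Z^2-C .
$$
We conclude that
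$$
\frac53\int|\nabla Z|^2\le\frac32\int VZ^2+\frac{b(b-2)}3\int w_\tau^2Z^2+C\le\Big(\frac32+\frac{41}{300}\Big)\int|\nabla Z|^2+C,
$$
with $C$ independent of $\tau$.

Since $\frac53-\frac32-\frac{41}{300}=\frac3{100}>0$, the energy of $Z$ is bounded independently of $\tau$. By (5.2), so is
$$
\int w_\tau^2Z^2=\int w_\tau^6\,(G+\tau)^{-1/10}.
$$
Let $\tau\downarrow0$ and apply monotone convergence. ∎

### 5.3. Proof of Proposition 5.1

Set
$$
p=\frac{39}{10},\qquad\varepsilon=\frac{19}{400\,p},\qquad z_\tau=w_\tau(G+\tau)^{-\varepsilon},\qquad z=z_0 .
$$
We have the identity
$$
w^2z^p=\big(w^6G^{-1/10}\big)^{39/40}\big(|\nabla G|^2\big)^{1/40}.
$$
Lemma 5.2 and Hölder's inequality therefore give
$$
\int w^2z^p<\infty. \tag{5.5}
$$

With $b=2+2\varepsilon$ we have $Z=z_\tau^2$. Outside $K$, wherever $z_\tau>0$, inequality (5.4) becomes
$$
\begin{aligned}
\Delta z_\tau+\tfrac34Vz_\tau&\ge\frac{|\nabla z_\tau|^2}{3z_\tau}+\frac{2b}3\nabla f_\tau\cdot\nabla z_\tau+\Big(\frac b2-\frac{b^2}6\Big)w_\tau^2z_\tau\\
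&\ge-\frac{b(b-1)}2\,w_\tau^2z_\tau\ \ge\ -2w^2z .
\end{aligned} \tag{5.6}
$$
We now construct a supersolution that dominates a multiple of $z$.

**Step 1. Existence.** By (5.1) and a partition of unity, there is a continuous $\eta>0$ with $\int\eta<\infty$ and $\int\eta\varphi^2\le\int|\nabla\varphi|^2$ for all $\varphi\in\mathcal D$. Choose a smooth function $F$ with
$$
2w^2z<F<2w^2z+\eta .
$$
By (1.3), the operator $-\Delta-\frac34V$ is coercive on each $\Omega_j$ and satisfies the maximum principle there. The Dirichlet problems
$$
-\Delta\rho_j-\tfrac34V\rho_j=F\ \text{ in }\Omega_j,\qquad\rho_j=0\ \text{ on }\partial\Omega_j
$$
thus have positive solutions, and these increase with $j$.

Multiply the equation by $\rho_j^{p-1}$, and put $U=\rho_j^{p/2}$, extended by zero. Using (1.3), Hölder's inequality, (5.2) and (5.5),
$$
\begin{aligned}
\Big(\frac{4(p-1)}{p^2}-\frac34\Big)\int|\nabla U|^2&\le\int F\rho_j^{p-1}\\
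&\le2\Big(\int w^2z^p\Big)^{\frac1p}\Big(\int w^2U^2\Big)^{1-\frac1p}+\Big(\int\eta\Big)^{\frac1p}\Big(\int\eta U^2\Big)^{1-\frac1p}\\
&\le C\Big(\int|\nabla U|^2\Big)^{1-\frac1p}.
\end{aligned}
$$
Here $4(p-1)/p^2=1160/1521>3/4$. So $\int|\nabla U|^2$ is bounded independently of $j$.

By (5.1), the $\rho_j$ are bounded in $L^p_{\rm loc}$. By elliptic regularity, their limit is a smooth function $\rho>0$ with
$$
-\Delta\rho-\tfrac34V\rho=F>0 .
$$
In particular, $\Delta\rho\le0$ and $Q_\rho\ge\mathrm{Ric}+\frac34Vg\ge0$.

**Step 2. Two lower bounds.** Choose $c>0$ with $c\chi\le F$. The maximum principle gives $\rho\ge cG_j$ on $\Omega_j$. Hence
$$
\rho\ge cG. \tag{5.7}
$$

Next choose $C_0\ge1$ with $C_0\rho>z$ on $K$. For $\tau>0$, let $v=(z_\tau-C_0\rho)_+$. This function is locally Lipschitz. It lies in $L^2$, because $z_\tau\le\tau^{-1-\varepsilon}|\nabla G|$. The open set $\{v>0\}$ is disjoint from $K$, and on it (5.6) gives $\Delta v+\frac34Vv\ge0$.

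Test this inequality against $\varphi^2(v-\delta)_+$ and let $\delta\downarrow0$. We obtain
$$
\int|\nabla(\varphi v)|^2\le\frac34\int V\varphi^2v^2+\int v^2|\nabla\varphi|^2 .
$$
By (1.3), $\int|\nabla(\varphi v)|^2\le4\int v^2|\nabla\varphi|^2$, which tends to zero along standard cutoffs. Then (5.1) forces $v\equiv0$. Letting $\tau\downarrow0$, we conclude that
$$
|\nabla G^{-\varepsilon}|=\varepsilon z\le\varepsilon C_0\,\rho. \tag{5.8}
$$

**Step 3. Completeness and growth.** Consider any curve starting at $o$ with $\tilde g$-length at most $R$. By (5.8), $G^{-\varepsilon}\le C(1+R)$ along it. By (5.7), $\rho\ge c'(1+R)^{-1/\varepsilon}$ along it. Its $g$-length is therefore at most $C(1+R)^{1+1/\varepsilon}$.

Thus closed $\tilde g$-balls are $g$-bounded, hence compact. So $\tilde g$ is complete and $\rho$ is admissible.

Now use polar coordinates about $o$. The density $J$ is bounded on a small fixed ball, so Lemma 3.1(i) gives $J\le C(1+s)^4$ in every direction. Combining this with the bound on $g$-length,
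$$
\mu(\tilde B_R)\le C(1+R)^{5+4/\varepsilon}.
$$
This proves Proposition 5.1. ∎

## 6. Proof of Theorem B

Suppose that $M$ is nonparabolic, and take $\rho$ from Proposition 5.1. Then $Q_\rho\ge Q$, so $Q_\rho$ has two eigenvalues $\ge\kappa$ everywhere.

Because $\mu(\tilde B_R)$ grows at most polynomially, there are $D<\infty$ and $R_j\to\infty$ with
$$
\mu(\tilde B_{4R_j})\le D\mu(\tilde B_{R_j}).
$$
Indeed, if the growth is $O(R^a)$, then any $D>4^a$ works. Proposition 4.1 now gives $\mu(\tilde B_{2R_j})\le CR_j^2$, with $C$ independent of $j$.

Let $\varphi_j=1$ on $\tilde B_{R_j}$ and $\varphi_j=0$ outside $\tilde B_{2R_j}$, with $|\nabla\varphi_j|\le\rho/R_j$. These functions have compact support, and
$$
\int|\nabla\varphi_j|^2\le R_j^{-2}\mu(\tilde B_{2R_j})\le C .
$$
So $\varphi_j$ is bounded in $\mathcal D$ and converges locally to $1$. Hence $1\in\mathcal D$, contradicting (5.1).

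Therefore $M$ is parabolic. Inserting its cutoff functions in (1.3) gives $V\equiv0$, so $\mathrm{Ric}=Q\ge0$.

The constant function $\rho=1$ is now admissible. By Bishop–Gromov, the doubling hypothesis of Proposition 4.1 holds with $D=4^4$ at every center and scale. That proposition gives $\operatorname{vol}B_r\le C\kappa^{-1}r^2$. ∎

## 7. Proof of Corollary C

We use the following theorem of Cucinotta and Mondino.

> **[CM, Theorem 1.1].** Let $W$ be a complete connected Riemannian manifold with $\mathrm{Ric}\ge0$ and disconnected mean-convex boundary. Suppose that one boundary component $S$ is parabolic and convex, and that $\mathrm{Ric}_S\ge0$. Then $W$ is isometric to $S\times[0,\ell]$ for some $\ell>0$.

**Proof of (1).** We first find a stable hypersurface by the usual minimization argument (compare [ER, Section 3] and [CM]).

Attach disjoint open collars to the components of $\partial X$, and extend the metric. Fix a boundary component $S_1$, with collar $E_0$. For a compact exhaustion $K_j$ of $X$, minimize perimeter near $K_j$ among sets that agree with $E_0$ outside $K_j$. Comparison with small balls gives local perimeter bounds. A subsequence therefore converges to a set $E$ that minimizes perimeter under compactly supported changes inside $X$. The set $E$ contains $E_0$ and misses the other collars, so its boundary $\Gamma\subset X$ is nonempty.

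Since $\dim X\le7$, the hypersurface $\Gamma$ is smooth, minimal and stable in the interior of $X$. Near a point of $\Gamma\cap\partial X$, regularity for the perimeter problem with a smooth obstacle makes $\Gamma$ a $C^{1,\alpha}$ graph over $\partial X$. This graph is a weak supersolution of the minimal surface equation, while $\partial X$ is a subsolution. By the strong maximum principle, they coincide locally.

Thus each component $S$ of $\Gamma$ either lies in the interior or is a component of $\partial X$. In the second case, inward variations and mean convexity show that $S$ is minimal. They also give the stability inequality for nonnegative test functions, which implies it for all test functions.

In both cases $S$ is complete, two-sided and stable. By Theorem A, it is totally geodesic and parabolic, with $\mathrm{Ric}_S\ge0$.

If $S\subset\partial X$, apply the quoted theorem to $X$. Otherwise, cut $X$ along $S$, and let $W$ be the component containing $S_1$. A copy of $S$ is another boundary component of $W$. The quoted theorem gives $W=S\times[0,\ell']$, with $S_1=S\times\{\ell'\}$. Hence $S_1$ is totally geodesic and parabolic, with nonnegative Ricci curvature. A second application of the quoted theorem shows that $X$ is a product.

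**Proof of (2).** Cut $X$ along $\Sigma_1\cup\Sigma_2$. Since $X$ is connected, some component has copies of both hypersurfaces in its boundary. By (1), that component is a product, and those two copies form its whole boundary.

**Proof of (3).** Cutting $X$ along $\Sigma$ gives a connected manifold whose boundary is two copies of $\Sigma$. By (1), it is $\Sigma\times[0,\ell]$. The manifold $X$ is recovered by identifying the two ends by an isometry. ∎

## References

[CC] J. Cheeger, T. H. Colding, *Lower bounds on Ricci curvature and the almost rigidity of warped products*, Ann. of Math. 144 (1996).

[CCMMR] X. Cabré, G. Catino, L. Mari, P. Mastrolia, A. Roncoroni, *Gradient estimates for the Green kernel under spectral Ricci bounds, and the stable Bernstein theorem in $\mathbb R^4$*, arXiv:2604.14393.

[CLMS] O. Chodosh, C. Li, P. Minter, D. Stryker, *Stable minimal hypersurfaces in $\mathbf R^5$*, arXiv:2401.01492.

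[CLS] O. Chodosh, C. Li, D. Stryker, *Complete stable minimal hypersurfaces in positively curved 4-manifolds*, J. Eur. Math. Soc.; arXiv:2202.07708.

[CM] A. Cucinotta, A. Mondino, *A splitting theorem for manifolds with a convex boundary component and applications*, arXiv:2406.09784.

[CMR] G. Catino, P. Mastrolia, A. Roncoroni, *Two rigidity results for stable minimal hypersurfaces*, Geom. Funct. Anal. 34 (2024).

[ER] J. M. Espinar, H. Rosenberg, *Frankel property, maximum principle at infinity and splitting theorems for complete minimal hypersurfaces*, arXiv:2211.06392.

[F] D. Fischer-Colbrie, *On complete minimal surfaces with finite Morse index in three manifolds*, Invent. Math. 82 (1985).

[FS] D. Fischer-Colbrie, R. Schoen, *The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature*, Comm. Pure Appl. Math. 33 (1980).

[Ge] J. Ge, *Heat kernel geometry and Gromov's volume growth conjecture*, arXiv:2608.13553.

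[Gre] L. W. Green, *Auf Wiedersehensflächen*, Ann. of Math. 78 (1963).

[Gri] A. Grigor'yan, *Analytic and geometric background of recurrence and non-explosion of the Brownian motion on Riemannian manifolds*, Bull. Amer. Math. Soc. 36 (1999).

[Gro] M. Gromov, *Large Riemannian manifolds*, Lecture Notes in Math. 1201, Springer, 1986.

[HW] H. Hong, G. Wang, *Stable minimal hypersurfaces in positively curved 4-manifolds*, arXiv:2608.22261.

[ShY] Y. Shen, R. Ye, *On stable minimal surfaces in manifolds of positive bi-Ricci curvatures*, Duke Math. J. 85 (1996).

[SY1] R. Schoen, S.-T. Yau, *Harmonic maps and the topology of stable hypersurfaces and manifolds with non-negative Ricci curvature*, Comment. Math. Helv. 51 (1976).

[SY2] R. Schoen, S.-T. Yau, *Complete three-dimensional manifolds with positive Ricci curvature and scalar curvature*, Seminar on Differential Geometry, Ann. of Math. Stud. 102, 1982.

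[WY] W. Wylie, D. Yeroshkin, *On the geometry of Riemannian manifolds with density*, arXiv:1602.08000.
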